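\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ro}{\mathring{r}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}
{\hfill\rule{.5em}{1em}\medskip}

\begin{document}
\sloppy
\title{Positive Yamabe Constants, Weyl Curvature,\\
and the Smooth Structure of $\CP_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact oriented 4-manifold with a metric of positive scalar curvature
satisfying $\int|W_+|^2d\mu<\frac{9\pi^2}{7}(2\chi+3\tau)$ is shown to be
diffeomorphic to a connected sum of at most three complex projective planes.
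No constant larger than $\frac{4\pi^2}{3}$ could be used. One consequence is
a sharp conformal pinching theorem for $\CP_2$, which proves a conjecture of
Chang, Gursky, and Zhang for all manifolds with $b_2\neq0$.
\end{abstract}

\section{Introduction}

Let $M$ be a smooth, compact, connected, oriented 4-manifold. The
{\em Yamabe constant} of a conformal class $[g]$ on $M$,
$$Y_{[g]}=\inf_{g\in[g]}\frac{\int_M s_g\,d\mu_g}{\sqrt{\int_M d\mu_g}},$$
is positive exactly when $[g]$ contains a metric of positive scalar curvature
$s$. Using the perturbed Seiberg-Witten equations, LeBrun \cite{leb} proved
that $Y_{[g]}\leq12\sqrt2\pi$ when $b_1=0$ and $b_2=1$, and that equality
forces $M$ to be diffeomorphic to $\CP_2$. From this he recovered Poon's
theorem \cite{poon} that the Fubini-Study class is the only self-dual class
of positive Yamabe constant on such a manifold. Both results recognize the
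smooth structure from an {\em equation}. We will be concerned with
recognizing it from an inequality.

The relevant inequality is due to Gursky \cite{gur}. Let $W=W_++W_-$ be the
Weyl curvature, and let $\chi$ and $\tau$ be the Euler characteristic and
signature. If $Y_{[g]}>0$ and
\begin{equation}\label{gursky}
\int_M|W_+|^2d\mu<\frac{4\pi^2}{3}(2\chi+3\tau)(M),
\end{equation}
then $b_+=0$. The constant is sharp, since the two sides agree for every
K\"ahler-Einstein metric with $s>0$. Together with \cite{cgy1} and the
theorems of Donaldson and Freedman, this shows that $M$ is
{\em homeomorphic} to $k\overline{\CP}_2$ for some $k\leq3$, where $k=0$
means $S^4$.

Much less has been known about the diffeomorphism type. Chang, Gursky, and
Yang \cite{cgy2} proved that $M$ is the standard sphere if $Y_{[g]}>0$ and
$\int|W|^2d\mu<4\pi^2\chi$; the Fubini-Study metric gives equality here.
Chang, Gursky, and Zhang \cite{cgz} then showed that $\CP_2$ is the only
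example with $b_2\neq0$ when $4\pi^2$ is raised to $4\pi^2+\epsilon$, for an
unspecified $\epsilon>0$. Recently Lai \cite{lai} also excluded exotic
spheres from such a range. It is conjectured in \cite{cgz} that nothing but
$S^4$ and $\CP_2$ occurs until the constant reaches $16\pi^2/3$, its value
for $S^2\times S^2$.

Our main result determines the smooth structure when the constant in
(\ref{gursky}) is multiplied by $27/28$.

\begin{main}\label{A}
If $M$ carries a conformal class with $Y_{[g]}>0$ and
$$\int_M|W_+|^2d\mu<\frac{9\pi^2}{7}(2\chi+3\tau)(M),$$
then $M$ is diffeomorphic to $S^4$, $\overline{\CP}_2$,
$2\overline{\CP}_2$, or $3\overline{\CP}_2$.
\end{main}

This is enough to characterize the projective plane with the best possible
constant.

\begin{main}\label{B}
If $b_2(M)\neq0$, and $M$ carries a conformal class with $Y_{[g]}>0$ and
$$\int_M|W|^2d\mu<\frac{16\pi^2}{3}\chi(M),$$
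then $M$ is diffeomorphic to $\CP_2$. The product of two unit 2-spheres
shows that the inequality cannot be weakened.
\end{main}

For homotopy spheres we raise the constant of \cite{cgy2} from $4\pi^2$ to
$36\pi^2/7$. The conjecture of \cite{cgz} thus remains open only for exotic
4-spheres, and only between $36\pi^2/7$ and $16\pi^2/3$. We do not close
this last interval, and we do not know whether Theorem \ref{A} holds with
Gursky's constant.

The proof produces an anti-self-dual metric on $M$ by minimizing
$\int|W_+|^2d\mu$. The critical points of this functional are the Bach-flat
metrics, and the heart of the matter (\S\ref{basic}) is the estimate
$$\int|W_+|^2d\mu\geq\frac9{10}\int\left(\frac{s^2}{24}
-\frac{|\ro|^2}{2}\right)d\mu$$
for Bach-flat metrics with $Y_{[g]}>0$ and $W_+\not\equiv0$. Here $\ro$ is
the trace-free Ricci tensor. Gursky \cite{gur2} obtained this with constant
$1$ under the stronger assumption $\delta W_+=0$. In contrast to the
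rigidity theorem for Bach-flat metrics in \cite{cgy2}, no control of $W_-$
is required. Minimizing sequences are regularized (\S\ref{bubbles}) by the
fourth-order flow which Bour \cite{bour} used to prove a sphere theorem. In
our situation they may well form bubbles. These are split off one at a time,
shown to be anti-self-dual, and finally (\S\ref{types}) glued back on.

\section{The Basic Estimate}\label{basic}

Because of the bubbles, we must work with orbifolds. These will be connected,
oriented, and 4-dimensional, with finitely many singular points, each
modelled on $\RR^4/\Gamma$ for some $\Gamma\subset SO(4)$ acting freely on
$S^3$. They are compact unless we say otherwise. We regard $W_\pm$ as
endomorphisms of $\Lambda^\pm$, take $\Delta=\nabla^*\nabla$, and usually
omit $d\mu$. Set
$$\cW=\int|W_+|^2,\qquad
\cS=\int\left(\frac{s^2}{24}-\frac{|\ro|^2}{2}\right).$$
The orbifold characteristic numbers $\chi$ and $\tau$ are defined by
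\begin{equation}\label{gb}
12\pi^2\tau=\int\left(|W_+|^2-|W_-|^2\right),\qquad
4\pi^2(2\chi+3\tau)=2\cW+\cS,
\end{equation}
and do not depend on the metric. Both $\cW$ and $\cS$ are conformally
invariant. We call a metric, or its conformal class, {\em pinched} if
$$Y_{[g]}>0\quad\mbox{and}\quad\cW<\tfrac9{10}\cS .$$
By (\ref{gb}), this is the hypothesis of Theorem \ref{A}. The second
inequality can also be written
\begin{equation}\label{Slow}
\cS>\frac{10\pi^2}{7}(2\chi+3\tau),
\end{equation}
and it implies that $\cS$ and $2\chi+3\tau$ are positive.

Let $\cU=\odot^2_0\Lambda^+$ be the bundle in which $W_+$ lives, and consider
the equation
\begin{equation}\label{eq}
\left(\nabla^c\nabla^d+\tfrac12\ro^{cd}\right)U_{acbd}=0,
\qquad U\in\Gamma(\cU).
\end{equation}
It is conformally invariant when $U$ is rescaled in the same way as $W_+$.
A metric is Bach-flat iff $U=W_+$ is a solution. When $W_+=0$, the solutions
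form the cokernel of the linearization of $W_+$, and the metric is called
{\em unobstructed} if this cokernel is zero. In both cases $U$ commutes with
$W_+$.

\begin{thm}\label{est}
Let $(M,[g])$ be an orbifold with $Y_{[g]}>0$. If (\ref{eq}) has a solution
$U\not\equiv0$ which commutes with $W_+$ at every point, then
$\cW\geq\frac9{10}\cS$.
\end{thm}

For anti-self-dual manifolds, this is contained in a theorem of Gover and
Gursky \cite{gg}. From their work we take the idea of combining weighted
Weitzenb\"ock formulas for $U$ and its divergence, in a conformal gauge
where $\Delta s$ can be traded for curvature.

We begin with some algebra. Identify vectors with 1-forms, and let
$I_1,I_2,I_3$ be a local frame for $\Lambda^+$ consisting of orthogonal
complex structures with $I_1I_2=I_3$. Then $U$ and $W_+$ are trace-free
symmetric matrices $U_{ij}$ and $W_{ij}$, and a $\Lambda^+$-valued 1-form is
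a triple $v=(v_1,v_2,v_3)$. Repeated indices are summed, and
$|U|^2=U_{ij}U_{ij}$, $|v|^2=\langle v_i,v_i\rangle$. Let $\cV$ be the
rank-8 bundle of triples with $I_iv_i=0$, and define
$$\begin{array}{ll}
a:T^*\otimes\cU\to\cV,& a(\xi\otimes U)_i=U_{ij}I_j\xi,\\[3pt]
b:T^*\otimes\cV\to\Lambda^-\otimes\Lambda^+,\quad&
b(\xi\otimes v)_i=(\xi\wedge v_i)^-.
\end{array}$$

\begin{lem}\label{alg}
One has $|Z|^2\geq\frac25|a(Z)|^2$ on $T^*\otimes\cU$, and
$|Z|^2\geq\frac34|b(Z)|^2$ on $T^*\otimes\cV$. For $v\in\cV$,
$$|W_{ij}\langle v_i,v_j\rangle|\leq\tfrac1{\sqrt6}|W_+||v|^2,\qquad
|\ro(v_i,v_i)|\leq\tfrac12|\ro||v|^2 .$$
\end{lem}
\begin{proof}
The targets of $a$ and $b$ are irreducible under $SO(4)$, so $aa^*$ and
$bb^*$ are scalars. If $e_c$ is an orthonormal basis, then
$\sum_c|a(e_c\otimes U)|^2=4|U|^2$ and
$\sum_c|b(e_c\otimes v)|^2=\frac32|v|^2$. Taking traces gives
$aa^*=\frac{4\cdot5}{8}=\frac52$ and
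$bb^*=\frac{(3/2)\cdot8}{9}=\frac43$.

For the rest, rotate the frame $I_i$ so that the $v_i$ are mutually
orthogonal. Since the vectors $I_iv_i$ sum to zero, the numbers $|v_i|$ are
the sides of a triangle, and Heron's formula shows that
$\sum|v_i|^4\leq\frac12|v|^4$. The trace-free part of the $3\times3$ matrix
$\langle v_i,v_j\rangle$ therefore has squared norm at most
$(\frac12-\frac13)|v|^4$. Likewise, the trace-free part of the $4\times4$
matrix $v_i\otimes v_i$ has squared norm at most $(\frac12-\frac14)|v|^4$.
\end{proof}

From now on, $v=a(\nabla U)$; this is a multiple of the divergence of $U$.
The operators $d$ and $\delta$ on $\Lambda^+$-valued forms are coupled to the
Levi-Civita connection.

\begin{lem}\label{sys}
If $U$ solves (\ref{eq}) and commutes with $W_+$, then
$$\delta v=0,\qquad|d^-v|^2\leq\tfrac13|\ro|^2|U|^2.$$
\end{lem}
\begin{proof}
Since the $I_j$ are skew, $\delta v$ involves only the skew part of
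$\nabla\nabla U$. It is thus an equivariant bilinear expression in $U$ and
the curvature, with values in $\Lambda^+$. Any such expression is a multiple
of $[W_+,U]$.

Next, $\Lambda^-\otimes\Lambda^+\cong\odot_0^2T^*$ occurs exactly once in
$T^*\otimes T^*\otimes\cU$. Equation (\ref{eq}) says that this component of
$\nabla\nabla U+P\otimes U$ vanishes, where $P=\ro/2$. We may therefore
compute $d^-v$ by substituting $-P\otimes U$ for $\nabla\nabla U$. The result
is $d^-v_i=-U_{ij}\beta_j$, where $\beta_j=e_c\wedge I_jPe_c$ is the 2-form
associated with the skew endomorphism $I_jP+PI_j$. Write $P=I_kN_k$ with
$N_k\in\Lambda^-$. Then $\beta_j=-2N_j$, so that
$\sum|\beta_j|^2=2|P|^2=\frac12|\ro|^2$. Finally, the square of each
eigenvalue of $U$ is at most $\frac23|U|^2$.
\end{proof}

We need two Weitzenb\"ock formulas. The first is the standard one for the
divergence on $\cU$:
\begin{equation}\label{w1}
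\int|v|^2=\int\left[|\nabla U|^2+\frac s2|U|^2
-6\,{\rm tr}(W_+U^2)\right].
\end{equation}
Here $6\,{\rm tr}(W_+U^2)\leq\sqrt6|W_+||U|^2$, because the trace-free part
of $U^2$ has norm $|U|^2/\sqrt6$. The second is the formula
\begin{equation}\label{w2}
2\delta d^-+d\delta=\nabla^*\nabla+r+2F^+
\end{equation}
for 1-forms with values in a bundle of curvature $F$, where $r$ is the Ricci
tensor and $(F^+v)(X)=F^+(e_c,X)v(e_c)$. To evaluate the last term for
$\Lambda^+$, diagonalize $W_++\frac s{12}$, with eigenvalues $A_k$. Then
$(F^+v)_m=-\sum_{k,i}A_k\varepsilon_{kim}I_kv_i$. For $v\in\cV$ we have
$-2\langle I_1v_2,v_3\rangle=|v|^2-2|v_1|^2$, together with its cyclic
permutations, so $\langle F^+v,v\rangle=\sum_kA_k(|v|^2-2|v_k|^2)$. By
Lemma \ref{alg},
\begin{align}
\langle(r+2F^+)v,v\rangle
&=\frac{5s}{12}|v|^2-4W_{ij}\langle v_i,v_j\rangle+\ro(v_i,v_i)\nonumber\\
&\geq\left(\frac{5s}{12}-\frac4{\sqrt6}|W_+|-\frac12|\ro|\right)|v|^2.
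\label{curv}
\end{align}

Now introduce the function
$$q=\Delta s+\frac{s^2}4-3|\ro|^2-\frac{20}3|W_+|^2,$$
whose integral is the conformal invariant $6(\cS-\frac{10}9\cW)$.

\begin{prop}\label{weighted}
Suppose that $s>0$, and that $U$ solves (\ref{eq}) and commutes with $W_+$.
Then
$$\int q\left(\frac{|U|^2}s+\frac{27}8\frac{|v|^2}{s^2}\right)\leq0.$$
\end{prop}
\begin{proof}
Put $\xi=d\log s$, $y=a(\xi\otimes U)$, and $z=b(\xi\otimes v)$. Integration
by parts gives
$$\int|\nabla U|^2=\int\left[|\nabla U-\xi\otimes U|^2
+\frac{\Delta s}s|U|^2\right],$$
and $|\nabla U-\xi\otimes U|^2\geq\frac25|v-y|^2$ by Lemma \ref{alg}. Since
$\frac{20}{3s}|W_+|^2-\sqrt6|W_+|\geq-\frac9{40}s$, we also have
$$\frac{\Delta s}s+\frac s2-\sqrt6|W_+|\geq
\frac qs+\frac{3|\ro|^2}s+\frac s{40}.$$
Hence (\ref{w1}) and Lemma \ref{sys} imply that
\begin{equation}\label{first}
0\geq\int\left[\frac25|y-v|^2-|v|^2+\frac s{40}|U|^2
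+\frac9s|d^-v|^2+\frac qs|U|^2\right].
\end{equation}

Next apply (\ref{w2}) to $v$ and take the $L^2$ inner product with $v/s$.
Since $\delta v=0$, the left side becomes
$\int\frac2s\langle d^-v,d^-v-z\rangle$. With $Z=\nabla v-\xi\otimes v$,
another integration by parts gives
$$\int\Big\langle\nabla v,\nabla\frac vs\Big\rangle
=\int\left[\frac{|Z|^2}s+\frac{\Delta s}{2s^2}|v|^2\right].$$
Completing the squares in $|W_+|$ and $|\ro|$, we find that
$$\frac{\Delta s}{2s}+\frac{5s}{12}-\frac4{\sqrt6}|W_+|-\frac12|\ro|
\geq\frac q{2s}+\left(\frac7{24}-\frac15-\frac1{24}\right)s
=\frac q{2s}+\frac s{20}.$$
So (\ref{curv}) yields
\begin{equation}\label{mid}
0\geq\int\left[\frac{|Z|^2-2\langle d^-v,d^-v-z\rangle}s
+\frac{|v|^2}{20}+\frac q{2s^2}|v|^2\right].
\end{equation}

We bound $|Z|^2$ from below using two of its irreducible components. Let
$\Theta=e_c\otimes a(e_c\otimes U)\in T^*\otimes\cV$. Then
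$|\Theta|^2=4|U|^2$, and $b(\Theta)=0$ because $e_c\wedge I_je_c$ is
self-dual. Moreover,
$$\int\langle Z,\Theta\rangle=-\int\left[|v|^2+\langle v,y\rangle\right].$$
For any constant $t$, Lemma \ref{alg} gives
$|Z+ts\Theta|^2\geq\frac34|d^-v-z|^2$. We also have
$$\tfrac34|d^-v-z|^2-2\langle d^-v,d^-v-z\rangle\geq-\tfrac43|d^-v|^2.$$
Thus (\ref{mid}) implies that
\begin{equation}\label{second}
\begin{split}
0\geq\int\Big[\Big(\frac1{20}+4t\Big)|v|^2&+2t\langle v,y-v\rangle
-4t^2s|U|^2\\
&-\frac4{3s}|d^-v|^2+\frac q{2s^2}|v|^2\Big].
\end{split}
\end{equation}

Take $t=3/100$, and add $27/4$ times (\ref{second}) to (\ref{first}). The
terms in $d^-v$ cancel. The terms containing $q$ are those in the statement,
and what remains is
$$\frac25|y-v|^2+\frac{81}{200}\langle v,y-v\rangle+\frac{59}{400}|v|^2
+\frac7{10000}s|U|^2 .$$
This is non-negative, since
$(\frac{81}{200})^2<4\cdot\frac25\cdot\frac{59}{400}$.
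\end{proof}

To finish, we choose the conformal factor so that the weight in Proposition
\ref{weighted} is essentially constant.

\medskip\noindent{\bf Proof of Theorem \ref{est}.}
Fix $g\in[g]$ with $s>0$, and let $L=6\Delta+s$. Given a small $\epsilon>0$,
we seek $\hat g=u^2g$ with $\hat s>0$ and
\begin{equation}\label{gauge}
\frac{|\hat U|^2+\epsilon}{\hat s}
+\frac{27}8\frac{|\hat v|^2}{\hat s^2}=1,
\end{equation}
where quantities with hats are computed from $\hat g$. We have
$\hat s=u^{-3}Lu$ and $|\hat U|=u^{-2}|U|$. The function $|\hat v|^2$ depends
smoothly on $(x,u,du)$, and
$|\hat v|\leq u^{-3}(|v|+C_0|U||du|/u)$ for a universal constant $C_0$.
Solving (\ref{gauge}) for its positive root turns it into an equation
$Lu=f(x,u,du)$, where $f$ is smooth for $u>0$ and
$$\frac{|U|^2}u+\epsilon u^3\leq f\leq\frac{|U|^2}u+\epsilon u^3+2|v|
+2C_0|U|\frac{|du|}u .$$

Choose a constant $C$ so large that $sC>|U|^2/C+1+2|v|$ everywhere, and
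suppose that $\epsilon<C^{-3}$. Let $c$ be the minimum of
$L^{-1}(|U|^2/C)$. The maximum principle gives $0<c<C$. Replace the argument
$u$ of $f$ by its truncation to $[c,C]$. By the maximum principle again, any
solution of $Lu=\sigma f$ with $0\leq\sigma\leq1$ satisfies $0\leq u\leq C$.
Since $f$ grows at most linearly in $du$, elliptic estimates and
interpolation bound these solutions in $L^p_2$ for every $p<\infty$. The
Leray-Schauder theorem therefore provides a solution for $\sigma=1$. It
satisfies $Lu\geq|U|^2/C$, so $u\geq c$. The truncation thus has no effect,
and $u$ is a smooth solution of (\ref{gauge}).

Now apply Proposition \ref{weighted} to $\hat g$. Because
$\int\hat s^{-1}\hat\Delta\hat s\,d\hat\mu\leq0$, we obtain
$$6\left(\cS-\frac{10}9\cW\right)=\int\hat q\,d\hat\mu
\leq\epsilon\int\frac{\hat q}{\hat s}\,d\hat\mu
\leq\frac\epsilon4\int\hat s\,d\hat\mu .$$
But $\int\hat s\,d\hat\mu=\int uLu\leq C\int Lu\leq C^2\int s$, and this
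bound is independent of $\epsilon$. Letting $\epsilon\to0$ proves the
theorem. \hfill\rule{.5em}{1em}\medskip

Applying the theorem first to $U=W_+$, and then to an arbitrary solution of
(\ref{eq}), we obtain the statement that will be used below.

\begin{cor}\label{rigid}
A pinched Bach-flat orbifold is anti-self-dual and unobstructed.
\end{cor}

\section{Minimizing Sequences and Bubbles}\label{bubbles}

The next lemma is familiar for manifolds; see \cite{gur}. The Yamabe infimum
need not be attained on an orbifold, so we give proofs which do not use a
minimizer. Write $s=s_+-s_-$, with $s_\pm=\max(\pm s,0)$.

\begin{lem}\label{yam}
Let $(M,g)$ be an orbifold.
\begin{description}
\item{(a)} If $Y_{[g]}\geq0$, then $Y_{[g]}^2\leq\int s_+^2$ and
$\inf_{[g]}\int s^2=Y_{[g]}^2$. For the local group $\Gamma$ of any point,
$$24\,\cS\leq Y_{[g]}^2\leq384\pi^2/|\Gamma|.$$
\item{(b)} If $\int s_-^2<24\,\cS$, then $Y_{[g]}>0$.
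\item{(c)} If $Y_{[g]}>0$ and $\cS>0$, then $b_1(M)=0$.
\end{description}
\end{lem}
\begin{proof}
(a) The first claim is the Cauchy-Schwarz inequality. If $g$ has unit volume,
the lowest eigenvalue $\lambda$ of $6\Delta+s$ lies between $0$ and $\int s$.
For the corresponding eigenfunction $u$, the metric $u^2g$ has
$\int s^2=\lambda^2$. This identifies the infimum and bounds $\cS$. The last
inequality comes from Aubin's test functions, concentrated at the given
point \cite{ab}.

(b) If $Y_{[g]}\leq0$, then $6\Delta+s+ts_-$ has lowest eigenvalue zero for
some $t\in[0,1]$. For the corresponding eigenfunction $u$, the $C^2$ metric
$u^2g$ has scalar curvature $-ts_-u^{-2}$. Hence $24\,\cS\leq\int s_-^2$.

(c) Let $\theta\not\equiv0$ be a harmonic 1-form. The Bochner formula and the
refined Kato inequality $|\nabla\theta|^2\geq\frac43|d|\theta||^2$ show that
$u=|\theta|^{2/3}$ satisfies
$\int(6|du|^2+su^2)\leq2\sqrt3\int|\ro|u^2$. So if $b_1\neq0$, every metric
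in $[g]$ has $Y_{[g]}^2\leq12\int|\ro|^2$. By (a), this gives $\cS\leq0$.
\end{proof}

For the rest of this section, fix an orbifold $M$ with a pinched metric
$g_0$. For $\eta>0$, let ${\cal A}_\eta$ be the set of metrics on $M$ with
$$Y_{[g]}>0,\qquad\cW(g)\leq\cW(g_0)+\eta,\qquad
\int s^2\leq Y_{[g]}^2+\eta.$$
We take $\eta$ so small that
$\cW(g_0)+\eta<\frac{9\pi^2}7(2\chi+3\tau)$. The members of ${\cal A}_\eta$
are then pinched, with a uniform margin. By (\ref{Slow}) and Lemma \ref{yam},
they satisfy $\int s_-^2\leq\eta$ and $Y_{[g]}\geq Y_0$, where $Y_0>0$
depends only on $M$. By (\ref{gb}), their curvature tensors $\cR$ are bounded
in $L^2$.

\begin{prop}\label{dich}
Either $M$ has a pinched Bach-flat metric, or there are metrics
$g_j\in{\cal A}_\eta$ and points $p_j$ such that $(M,g_j,p_j)$ converges
smoothly to a complete non-compact orbifold $X$ which is scalar-flat and
Bach-flat, but not flat.
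\end{prop}
\begin{proof}
For small $\alp>0$, consider the scale-invariant functional
$$F_\alpha=\cW+\alpha\int s^2,$$
and let $m_\alpha$ be its infimum over metrics with $Y_{[g]}>0$. By Lemma
\ref{yam}(a), $m_\alpha\leq\cW(g)+\alpha Y_{[g]}^2$ for each such metric. So
when $\alpha$ is small, every metric with
\begin{equation}\label{near}
Y_{[g]}>0,\qquad F_\alpha(g)\leq m_\alpha+\alpha^2
\end{equation}
belongs to ${\cal A}_\eta$. Starting from a unit-volume metric of this kind,
run the flow $\partial_tg=-{\rm grad}\,F_\alpha$, which preserves the volume.
Since $F_\alpha$ decreases, $\cS$ remains positive, and Lemma \ref{yam}(a)
prevents $Y_{[g]}$ from reaching zero. Thus (\ref{near}) persists.

Short-time existence and smoothing estimates for this flow are proved in
\cite{bour}. They rest on DeTurck's trick, linear parabolic theory, and
integration by parts, all of which are available on orbifolds. Let us recall
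the form of the estimates. The gradient of $\cW$ is a constant multiple of
the Bach tensor, and that of $\int s^2$ is
$2\nabla^2s+2(\Delta s)g-2s\ro$. Consequently
$$\partial_t\cR=-c_0\Delta^2\cR+g*\nabla^4s+\cdots,\qquad
\partial_ts=-6\alpha\Delta^2s+\cdots,$$
where $c_0>0$ is universal and the omitted terms have the form
$\nabla^2\cR*\cR+\nabla\cR*\nabla\cR+\cR*\cR*\cR$. As long as $|\cR|\leq1$,
integration by parts and interpolation give
$$\frac d{dt}\int\left(|\nabla^k\cR|^2+\Lambda|\nabla^ks|^2\right)
+c_0\int|\nabla^{k+2}\cR|^2\leq C\int|\cR|^2$$
for suitable $\Lambda$ and $C$ depending on $k$ and $\alpha$. Every
derivative of $\cR$ is therefore bounded in $L^2$ after any fixed positive
time.

When $|\cR|\leq1$, the condition $Y_{[g]}\geq Y_0$ is a uniform Sobolev
inequality. It converts these bounds into pointwise bounds, and it bounds the
volumes of unit balls from below. Hence the flow continues while its
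curvature is bounded. Moreover, by the orbifold compactness theorem
\cite{lu,kl}, any pointed sequence with these curvature and volume bounds has
a smoothly convergent subsequence.

Suppose that, for some small $\alpha$, the curvature is unbounded along the
flow. Choose $(p_j,t_j)$ so that $K_j=|\cR|(p_j,t_j)$ is the maximum of
$|\cR|$ for $t\leq t_j$, and $K_j\to\infty$. The flows
$K_jg(t_j+K_j^{-2}t)$, for $-1\leq t\leq0$, have $|\cR|\leq1$. Since
$F_\alpha$ is monotone and bounded below, its decrease along the $j$-th of
them tends to zero. A subsequence of $g_j=K_jg(t_j)$ therefore converges to a
complete, non-flat orbifold $X$ on which ${\rm grad}\,F_\alpha=0$. The
volumes of the $g_j$ tend to infinity, so $X$ is non-compact and has infinite
volume. The trace of the equation is $\Delta s=0$. An $L^2$ harmonic function
on a complete space is constant, so $s=0$. The equation now says that $X$ is
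Bach-flat.

Suppose instead that the curvature stays bounded for each small $\alpha$.
Then each flow exists for all time, and its diameter is bounded because its
volume is. Taking a limit as $t\to\infty$, modulo diffeomorphisms, we obtain
a unit-volume critical metric $g_\alpha$ on $M$ satisfying (\ref{near}). Its
scalar curvature is constant and bounded independently of $\alpha$, and its
Bach tensor is a fixed multiple of $\alpha s\ro$. Since $s$ is constant, the
stationary form of the above estimate holds with constants independent of
$\alpha$.

Now let $\alpha\to0$. If the curvature of $g_\alpha$ is bounded along a
subsequence, we obtain a Bach-flat metric in ${\cal A}_\eta$. If not, we
rescale so that $\max|\cR|=1$, take base points where the maximum is
attained, and obtain a limit $X$ as in the statement.
\end{proof}

If two orbifolds have points whose tangent cones are identified by an
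orientation-reversing isometry, their connected sum at these points is formed
along $S^3/\Gamma$. We denote it by $\#$, and allow $\Gamma$ to be trivial.

\begin{prop}\label{split}
Suppose that $M$ has a pinched metric, but no pinched anti-self-dual metric.
Then $M=N\#\hat X$, where $N$ has a pinched metric and $\hat X$ has a pinched
anti-self-dual metric. Moreover,
\begin{equation}\label{mono}
(2\chi+3\tau)(N)\geq(2\chi+3\tau)(M),\qquad\tau(N)\geq\tau(M),
\end{equation}
and at least one of these inequalities is strict.
\end{prop}
\begin{proof}
Take $\eta$ as above, and also smaller than $Y_0^2$ and than
$\frac{240\pi^2}7(2\chi+3\tau)(M)$. By Corollary \ref{rigid}, the second
alternative of Proposition \ref{dich} holds. The limit $(X,g_X)$ has
$\int|\cR|^2<\infty$, and
\begin{equation}\label{sob}
Y_0\|u\|_{L^4}^2\leq6\|du\|_{L^2}^2\qquad\forall u\in C_c^\infty(X).
\end{equation}
Tian and Viaclovsky \cite{tv1,tv2} proved that a complete scalar-flat
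Bach-flat space with these two properties has finitely many ends, each
asymptotically locally Euclidean (ALE). Their argument uses the equations
only outside a compact set, so the finitely many singular points of $X$ do
not affect it. By \cite{str,av}, each end is ALE of order two. That is, it
has coordinates in which $g_X$ differs from the flat metric of
$\RR^4/\Gamma$ by $O(|x|^{-2})$, with the corresponding decay of derivatives.

We claim that there is only one end. A cross-section of an end embeds in $M$
for large $j$, and by Lemma \ref{yam}(c) it divides $M$ into two pieces $M'$
and $M''$. If $X$ had a second end, the $g_j$-volumes of both pieces would
tend to infinity. Test the Yamabe constant on a function which equals $1$ on
$M'$ and falls to zero across a fixed collar. This gives
$$Y_{[g_j]}\,{\rm Vol}(M')^{1/2}\leq
C+\|s\|_{L^2(M')}{\rm Vol}(M')^{1/2},$$
and similarly for $M''$. Hence $\int_Ms^2\geq2Y_{[g_j]}^2-o(1)$, which is
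impossible in ${\cal A}_\eta$.

Next we compactify $X$. Far out on the end there is a harmonic function
$\varphi=|x|^{-2}(1+O(|x|^{-1}))$. In the coordinates $x'=x/|x|^2$, the
metric $\varphi^2g_X$ is scalar-flat and Bach-flat on a punctured ball modulo
$\Gamma$. It differs from the flat metric by a tensor whose $k$-th
derivatives are $O(|x'|^{1-k})$. By the removable singularity theorem of
\cite{str,av}, such a metric extends as a smooth orbifold metric after a
change of coordinates. Thus $\hat X=X\cup\{\infty\}$ is a Bach-flat conformal
orbifold. Since a point has zero capacity, (\ref{sob}) shows that its Yamabe
constant is positive. The function $1/\varphi$ is harmonic for the extended
metric, with a pole at $\infty$. Inverted normal coordinates at $\infty$ are
therefore also ALE coordinates for $g_X$, and we use these from now on.
Comparing the Gauss-Bonnet formulas for $X$ and $\hat X$ gives
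\begin{equation}\label{SX}
\cS(\hat X)=\frac{16\pi^2}{|\Gamma|}-\frac12\int_X|\ro|^2 .
\end{equation}

For large $R$, let $X_R\subset X$ be the compact region bounded by $|x|=R$.
For large $j$, regard $X_{2R}$ as a subset of $M$. Remove $X_R$ and replace
it by the ball of radius $R$ in $\RR^4/\Gamma$. The resulting orbifold $N$
satisfies $M=N\#\hat X$. Give $N$ a metric $h$ which is flat on this ball,
equals $g_j$ outside $X_{2R}$, and interpolates between them by a fixed
cut-off function of $|x|/R$. Given $\epsilon>0$, we can choose first $R$ and
then $j$ so large that
$$\cW(h)\leq\cW(g_j)+\epsilon,\qquad\int_Ns_-^2\leq\eta+\epsilon,$$
and
\begin{equation}\label{SN}
\left|\,\cS(h)-\cS(g_j)-\frac12\int_X|\ro|^2\right|\leq\epsilon.
\end{equation}
For small $\epsilon$ it follows that $\cW(h)<\frac9{10}\cS(h)$, and Lemma
\ref{yam}(b) gives $Y_{[h]}>0$. Thus $h$ is pinched.

Because $N$ has a point with local group $\Gamma$, Lemma \ref{yam}(a) gives
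$\cS(h)\leq16\pi^2/|\Gamma|$. Together with (\ref{SX}) and (\ref{SN}), this
shows that $\cS(\hat X)\geq\cS(g_j)-\epsilon$. We also have
$\cW(\hat X)\leq\cW(g_0)+\eta$. Hence $\hat X$ is pinched, and by Corollary
\ref{rigid} it is anti-self-dual.

Finally, $\chi(M)=\chi(N)+\chi(\hat X)-2/|\Gamma|$ and
$\tau(M)=\tau(N)+\tau(\hat X)$. By (\ref{gb}) and (\ref{SX}), the differences
between the two sides in (\ref{mono}) are therefore
$$\frac1{8\pi^2}\int_X|\ro|^2\qquad\mbox{and}\qquad
\frac1{12\pi^2}\int_X|W_-|^2 .$$
They cannot both vanish, since $X$ is not flat.
\end{proof}

\section{Diffeomorphism Types}\label{types}

We reassemble the pieces using the gluing theorem of Donaldson-Friedman
\cite{df} and Floer \cite{floer}, in the orbifold form due to Kovalev and
Singer \cite{ks}. It states that a connected sum of two unobstructed
anti-self-dual orbifolds carries anti-self-dual metrics, obtained as follows.
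Each punctured orbifold is conformally rescaled so as to have an
asymptotically cylindrical end, and the two ends are spliced along a neck of
length $\ell$. The spliced metric is then corrected by a tensor whose $C^2$
norm tends to zero as $\ell\to\infty$.

If both summands have positive Yamabe constant, so does the sum for large
$\ell$. Indeed, let $g$ be a metric with $s>0$ on a summand, and let $G$ be
the Green's function of $6\Delta+s$ at the gluing point, normalized so that
$G\sim{\rm dist}^{-2}$. The metric $Gg$ is asymptotically cylindrical. Its
scalar curvature
$$\tfrac12sG^{-1}+\tfrac32G^{-3}|dG|^2$$
is positive and tends to $6$ along the end. It is thus bounded away from
zero, and it remains positive after the splicing and the correction.

\begin{thm}\label{exist}
Every orbifold with a pinched metric has an anti-self-dual metric of positive
scalar curvature.
\end{thm}
\begin{proof}
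Start with $M_0=M$. As long as $M_i$ has no pinched anti-self-dual metric,
use Proposition \ref{split} to write $M_i=M_{i+1}\#\hat X_i$. We must show
that this process stops.

By (\ref{mono}) and (\ref{Slow}), the pinched metrics on all the $M_i$ have a
common positive lower bound for $\cS$. Lemma \ref{yam}(a) then bounds the
orders of their local groups, so only finitely many conjugacy classes of
groups occur. The numbers $\chi$ and $\tau$ differ from integers by a sum of
rational contributions, one from each singular point and depending only on
its group. They therefore lie in a fixed discrete subgroup of $\mathbb Q$.

On the other hand, a pinched metric has $\cW<\cS\leq16\pi^2$. By (\ref{gb}),
both $2\chi+3\tau$ and $\tau$ are bounded above. Their sum increases strictly
at each step, so there are only finitely many steps.

Some $M_n$ thus has a pinched anti-self-dual metric. Suppose that $M_{i+1}$
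has one. By Corollary \ref{rigid}, both it and the metric on $\hat X_i$ are
unobstructed. Gluing gives an anti-self-dual metric of positive scalar
curvature on $M_i$, and this is pinched because $(2\chi+3\tau)(M_i)>0$. The
theorem follows by downward induction on $i$.
\end{proof}

The results announced in the introduction now follow.

\medskip\noindent{\bf Proof of Theorem \ref{A}.}
By \cite{cgy1}, a conformal class with $Y_{[g]}>0$ and $\cS>0$ on a compact
4-manifold contains a metric of positive Ricci curvature. So $\pi_1(M)$ is
finite. By Theorem \ref{exist}, $M$ has an anti-self-dual metric with $s>0$.
The Weitzenb\"ock formula for self-dual 2-forms shows that $M$ and its
universal cover both have $b_+=0$. Both therefore have
$$\chi+\tau=2(1-b_1+b_+)=2,$$
and so $M$ is simply connected. Also $4-b_2=2\chi+3\tau>0$.

It remains to quote the classification of compact, simply connected,
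anti-self-dual manifolds with $s>0$ and $b_2=k\leq3$: each is diffeomorphic
to $k\overline{\CP}_2$. This is Kuiper's theorem \cite{kui} for $k=0$, and is
due to Poon for $k=1,2,3$; see \cite{poon,poon2,pp}.
\hfill\rule{.5em}{1em}\medskip

Conversely, each of these four manifolds has anti-self-dual metrics of
positive scalar curvature \cite{poon,lebsd}, so the list cannot be shortened.

\medskip\noindent{\bf Proof of Theorem \ref{B}.}
Orient $M$ so that $\tau\leq0$. Since $\int|W|^2=2\cW-12\pi^2\tau$, the
hypothesis reads
$$\cW<\frac{8\pi^2}3\chi+6\pi^2\tau .$$
This implies (\ref{gursky}), so $b_+=0$ by \cite{gur}. It also implies that
$\cS>0$, so $b_1=0$ by Lemma \ref{yam}(c). Thus $\chi=2+b_2$ and
$\tau=-b_2$, and
$$0\leq\cW<\frac{\pi^2}3(16-10\,b_2).$$
Hence $b_2=1$ and $\cW<2\pi^2<\frac{9\pi^2}7(2\chi+3\tau)$. Theorem \ref{A}
now applies. For the product of two unit spheres one has $\chi=4$ and
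$\int|W|^2=64\pi^2/3$, which proves the sharpness assertion.
\hfill\rule{.5em}{1em}\medskip

When $b_2=0$ we have $\tau=0$ and $\int|W|^2=2\cW$. The two theorems together
therefore give the following.

\begin{cor}
A compact oriented 4-manifold carrying a conformal class with $Y_{[g]}>0$ and
$\int|W|^2d\mu<\frac{36\pi^2}7\chi$ is diffeomorphic to $S^4$ or $\CP_2$.
\end{cor}

Theorem \ref{A} can also be read as an upper bound for Yamabe constants, in
which the Weyl curvature does not appear. One applies (\ref{Slow}) and Lemma
\ref{yam}(a), with $M$ oriented so that $\tau\leq0$.

\begin{cor}
Let $M$ be a compact oriented 4-manifold which is not diffeomorphic to $S^4$,
$\CP_2$, $2\CP_2$, or $3\CP_2$. Then every metric on $M$ with $Y_{[g]}>0$
satisfies
$$Y_{[g]}^2\leq\frac{240\pi^2}7(2\chi-3|\tau|)(M)+12\int_M|\ro|^2d\mu .$$
In particular, this holds on any exotic copy of one of these four manifolds,
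whereas it fails for some metric on each of the standard ones.
\end{cor}

\end{document}
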